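\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\newcommand{\pr}{\mathsf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\partial_{\bar z}}
\renewcommand{\Re}{\operatorname{Re}}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\title[Branching loci outside codimension three]{Branching loci of $\mathbb Z_2$-harmonic spinors are analytic outside a set of codimension three}
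\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For real-analytic ambient data, we prove that the branching locus of a $\mathbb Z_2$-harmonic spinor on an $n$-manifold is a real-analytic submanifold away from a closed set of Hausdorff dimension at most $n-3$. Nothing is assumed about the frequency, and the bound is attained. For smooth data, where this fails, we prove smoothness wherever the frequency is continuous, and $C^k$-rectifiability for every $k$. This extends the frequency-$\frac12$ theorem of Li, Parise and Zhang, and answers their question on the frequency jumping set.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a connected Riemannian manifold of dimension $n\ge3$. Let $E\to M$ be a bundle of Clifford modules with a metric and a compatible connection, and let $\D$ be its Dirac operator. A \emph{$\mathbb Z_2$-harmonic spinor} is a $W^{1,2}_{\rm loc}$ section $u$ of $E/\{\pm1\}$ with $\D u=0$ almost everywhere. We always assume $u\not\equiv0$. Such a spinor is continuous. Its zero set $Z_u$ contains the \emph{branching locus} $\mathcal B_u$, the closed set of points near which $u$ has no continuous lift to $E$. The frequency $N_u(p)$ is the order of vanishing of $u$ at $p$.

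Li, Parise and Zhang \cite{LPZ} proved that $\mathcal B_u$ is smooth, or real-analytic for real-analytic data, near each point of frequency $\frac12$. They expected the same wherever the frequency is locally constant. They also asked whether, for real-analytic data, the closed set
\[
\mathcal J_u=\{p\in\mathcal B_u: N_u|_{\mathcal B_u}\text{ is not constant near }p\}
\]
is $\mathcal H^{n-2}$-null, or even has dimension at most $n-3$. Our main theorem gives the stronger answer.

\begin{maintheorem}\label{A}
For real-analytic ambient data, $\dim_{\mathcal H}\mathcal J_u\le n-3$, and $\mathcal B_u\setminus\mathcal J_u$ is a real-analytic submanifold of codimension two.
\end{maintheorem}

The second assertion comes from the following result, which contains the main theorem of \cite{LPZ} because $N_u\ge\frac12$ is upper semicontinuous.

\begin{maintheorem}\label{B}
Suppose that $N_u|_{\mathcal B_u}$ is continuous at $p_0\in\mathcal B_u$. Then near $p_0$ it is constant, with value in $\frac12+\mathbb Z$, and $\mathcal B_u$ is a smooth submanifold of codimension two. This submanifold is real-analytic if the data are.
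\end{maintheorem}

\begin{remark}
We compare these statements with what is known.
\begin{enumerate}
\item (\emph{Earlier regularity results}) In dimensions up to four, Taubes \cite{Tau} obtained $C^1$-regularity on a dense open part of $\mathcal B_u$, and Zhang \cite{Zha} proved that $Z_u$ is rectifiable. For two-valued Dirichlet minimisers on $\R^n$, rectifiability is due to Krummel and Wickramasekera \cite{KW}. Krummel \cite{Kru} treated the analogue of Theorem~\ref{B} in that setting and conjectured the analogue of Theorem~\ref{A}. We use the Dirac equation throughout, so we do not settle his conjecture for general minimisers.
\item (\emph{Sharpness}) Taubes and Wu \cite{TW} found homogeneous spinors on $\R^3$ branched along four rays. Their products with $\R^{n-3}$ have $\dim\mathcal J_u=n-3$. Analyticity cannot be dropped: Chen and He \cite{CH} give a smooth metric on $\R^3$ and a $\mathbb Z_2$-harmonic $1$-form for which $\mathcal J_u$ is the middle-thirds Cantor set.
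\end{enumerate}
\end{remark}

\subsection{Proof strategy}
Near a point of frequency $\lambda=m/2$, the branching locus may split into as many as $m$ strands. We compare $u$ with curved single-strand models $\pm\Re(\zeta^\lambda a)$, and call a point \emph{flat} if such models approximate $u$ there to every order (Definition~\ref{flat}).

\textbf{Part I: expansions of all orders.} The component of $u$ transverse to the model satisfies a second-order inequality across $Z_u$. It controls the failure of the remaining component to satisfy a first-order linear system. This determines the blow-up limits, including the mass that concentrates where the strands split. The outcome is Theorem~\ref{B} and the following.

\begin{maintheorem}\label{C}
For smooth ambient data, the points of $Z_u$ which are not flat form a set of Hausdorff dimension at most $n-3$. For every $k$, the flat points are covered by countably many $C^k$ submanifolds of codimension two.
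\end{maintheorem}

The blow-up scheme descends from Simon \cite{Sim} and \cite{KW,LPZ}. Combining ans\"atze of arbitrary order with dimension reduction follows Franceschini and Zato\'n \cite{FZ} on the obstacle problem. The covering argument is that of Cheeger and Naber \cite{CN}.

\textbf{Part II: unique continuation from flat points.} For analytic data we improve an approximation of order $\kappa$ to one of order $(1+\sigma)\kappa$. The loss of radius is small enough that $j$ steps leave a radius $R_j\asymp1/j$. Moving the centre by about $R_j$ costs a bounded number of steps. Since $\sum R_j=\infty$, the frequency is constant on $Z_u$ near a flat point. Integer frequencies need an extra estimate, based on subtracting Taylor polynomials from a fundamental solution as in \cite{Saw,JK}.

\subsection{Organisation}
Section~\ref{s2} introduces the models and Section~\ref{s3} studies spinors close to them. Theorems~\ref{B} and~\ref{C} are proved in Section~\ref{s4}. Section~\ref{s5} collects linear estimates, Section~\ref{s6} proves the improvement step, and Section~\ref{s7} completes Theorem~\ref{A}.

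\part{Expansions of all orders}

\section{Models and their linearisation}\label{s2}

\subsection{Geometric setting}
We regard $E$ as real, trivialise it orthonormally, and put $\G(u,v)=\min_\pm|u\mp v|$ and $d=n-2$. We use the following facts from \cite[Section 2]{LPZ}; see also \cite{Tau}.
\begin{itemize}
\item On small balls, $u$ satisfies scale-invariant Caccioppoli and H\"older estimates in terms of its $L^2$-norm. Its branches are smooth off $Z_u$.
\item The frequency function $N_u(p,r)$ is almost monotone in $r$, with upper semicontinuous limit $N_u(p)$. Normalised blow-ups of bounded frequency subconverge, locally uniformly and in energy, to nonzero Euclidean solutions. A limit is homogeneous about any point where its frequency function is constant.
\end{itemize}
By stratification \cite{Whi}, outside a set of dimension at most $n-3$ every zero has a tangent map invariant along a $d$-plane. Integrations by parts across $Z_u$ are justified by a cutoff in $|u|/t$, since $\int_{0<|u|<t}|\nabla u|^2\to0$.

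Write $X=(z,y)\in\C\times\R^d$ and $P=\{z=0\}$. The Euclidean Dirac operator is
\[
\D_0=dz\cdot\partial_z+d\bar z\cdot\dbar+\D_y .
\]
The complexified fibre is the sum of the kernels $E^+$ of $dz\cdot$ and $E^-$ of $d\bar z\cdot$. They are conjugate, isotropic, and preserved by $dy^\alpha\cdot$. A homogeneous solution which is invariant along $P$ and vanishes there is a multiple of
\[
v_0=\pm\Re(z^\lambda a_0),\qquad \lambda=m/2,\quad m\in\mathbb Z_{>0},\quad a_0\in E^+,\quad |a_0|^2=2 .
\]
We call $(z,a_0)$, and its rotations, \emph{cylindrical data}. The map $TF=\Re(Fa_0)$ is an isometry from $\C$ onto a plane $\Pi$. Isotropy and the skew-symmetry of $\nu\cdot dy^\alpha\cdot$ give $\nu\cdot\Pi\perp dy^\alpha\cdot\Pi$ for every conormal $\nu$ of $P$. Hence
\begin{equation}\label{orth}
|\D_0TF|^2=4|\dbar F|^2+|\D_yTF|^2,\qquad 2|\D_yTF|^2=|\D_y(Fa_0)|^2 .
\end{equation}

\subsection{Curved models}
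A \emph{model} at $p$ is a pair $\bv=(\zeta,a)$. Here $\zeta$ is a complex-valued submersion vanishing at $p$, and $a$ is a section of $E\otimes\C$ with $a,\bar a$ independent. Its spinor and its \emph{residual} are
\[
v=\pm\Re(\zeta^\lambda a),\qquad \be=\lambda\,d\zeta\cdot a+\zeta\D a,\qquad\text{so that }\D v=\pm\Re(\zeta^{\lambda-1}\be).
\]
We use normal coordinates at $p$. To work \emph{at scale $r$} means to replace $u,\zeta,a,\be$ by $r^{-\lambda}u(r\cdot)$, $r^{-1}\zeta(r\cdot)$, $a(r\cdot)$, $\be(r\cdot)$. The excess is
\[
\E(\bv,r)=\|\G(u,v)\|_{L^2(B_1)}+\|\be\|_{C^1(B_1)}\quad\text{at scale }r .
\]

\begin{definition}\label{flat}
A point $p\in Z_u$ is \emph{flat} if $\lambda=N_u(p)\in\frac12\mathbb Z$ and, for every $N$, some polynomial model at $p$ has $\E(\bv,r)=O(r^N)$.
\end{definition}

If $\zeta=z$ and $\bv'-\bv=(\dot\zeta,\dot a)$ is bounded by $t$, then
\begin{equation}\label{pert}
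\begin{gathered}
\G(v,v')\le Ct(|z|+t)^{\lambda-1},\\
v'-v=\Re\big(z^{\lambda-1}(\lambda\dot\zeta a+z\dot a)\big)+O(t^2|z|^{\lambda-2})\quad\text{for }|z|>2t.
\end{gathered}
\end{equation}
For polynomials $\dot\zeta,\dot a$ we therefore call $\dot v=\Re(z^{\lambda-1}(\lambda\dot\zeta a_0+z\dot a))$ a \emph{tangent field}. We write $\dot\be$ for the corresponding linearised Euclidean residual.

\subsection{The linear problem}
Let $\V$ be the space of fields $w=TF+\psi$, with $\psi\perp\Pi$, which are defined off $P$, have the monodromy of $z^\lambda$, and satisfy
\[
\nabla^Gw:=(w,\nabla\psi,\dbar F,\partial_yF,z\partial_zF)\in L^2 .
\]
Put $\mathscr B_0(w,\phi)=\int\langle\D_0w,\D_0\phi\rangle$. We expand $F$ and $\psi$ in angular modes $\nu\in\lambda+\mathbb Z$, written $|z|^{|\nu|}e^{i\nu\theta}p(|z|,y)$. The one exception is the mode $-\frac12$ of $F$ when $m$ is odd. This \emph{singular mode} is written $z^{-1/2}p(|z|,y)$.

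\begin{lemma}\label{lin}
\begin{enumerate}
\item For $w\in\V$ with compact support in $B_1$,
\[
\mathscr B_0(w,w)=\|\nabla\psi\|^2+4\|\dbar F\|^2+\|\partial_yF\|^2\ge c\|\nabla^Gw\|^2,
\]
and $\|w\|_{L^2(|z|<t)}\le Ct^{1/2}\|\nabla^Gw\|$.
\item A solution of $\mathscr B_0(w,\cdot)=0$ in a ball centred on $P$ is an orthogonal sum of homogeneous solutions, of degrees in $\lambda+\mathbb Z$ and at least $-\frac12$. Each function $p$ is analytic, even in $|z|$, and determined by $p(0,\cdot)$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the singular mode, the middle expression in (i) is the Dirichlet integral of $p$ on a half-space of $\R^{n-1}$. The sum of the other modes lies in $H^1$, by Hardy's inequality for odd $m$ and by removability of $P$ for even $m$. There the expression is the usual Dirichlet integral. This gives both inequalities.

For the identity we may assume, by density, that only a smooth singular mode is present near $P$. The cross term between the normal part of $\D_0$ and $\D_y$ is a boundary integral of $\langle\nu\cdot w,\D_yw\rangle$ over $|z|=t$, where $\nu$ is the conormal. It vanishes because $w\in\Pi$ there.

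In (ii), the function $p$ of the singular mode is harmonic with Neumann boundary condition. Every other $p$ is an axially symmetric harmonic function on a domain in $\R^{2|\nu|+2}\times\R^d$, as in \cite[Lemma 4.1]{LPZ}. The assertions follow.
\end{proof}

The \emph{defects} of a solution are the functions $p(0,\cdot)$ of all modes with $|\nu|<\lambda$, other than the mode $\lambda-1$ of $F$.

\begin{lemma}\label{alg}
\begin{enumerate}
\item Every polynomial $\be$ with $a_0\wedge(dz\cdot\be)\equiv0\pmod z$ is of the form $\dot\be$.
\item A homogeneous solution $w\in\V$ of $\D_0w=0$ with zero defects is a tangent field with $\dot\be=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have
\[
\dot\be=(\lambda+z\partial_z)\,dz\cdot\dot a^-+d\bar z\cdot\dbar(\lambda\dot\zeta a_0+z\dot a^+)+\D_y(\lambda\dot\zeta a_0+z\dot a).
\]
The first two terms map onto the space in (i). The third maps into it and lowers the degree in $y$. Induction on that degree proves (i).

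In (ii), conjugate the negative nonsingular modes. This writes $w=\Re w^+$ with $w^+=z^{\lambda-1}(\lambda\dot\zeta a_0+z\dot a)$, where all modes of $w^+$ are at least $\lambda-1$ and the lowest lies in $\C a_0$. The field $\D_0w^+=z^{\lambda-1}\dot\be$ has zero real part. For odd $m$ this forces $\dot\be=0$. For even $m$ its modes are nonnegative and its zero mode lies in $E^+$, so again $\dot\be=0$.
\end{proof}

\section{Estimates near a curved model}\label{s3}

An \emph{$(\eps,\delta)$-configuration} consists of a rescaled multiple of $u$ and a model, in coordinates on $B_1$ with $\zeta=z$, such that
\[
\|\D-\D_0\|_{C^2}+\|a-a_0\|_{C^2}\le\eps,\qquad \|\G(u,v)\|_{L^2}+\|\be_1\|_{C^1}\le\delta .
\]
Here $\be=\be_1+\be_2$, with $\Re(z^{\lambda-1}\be_2)=0$ and $|\be_2|+|z||\nabla\be_2|\le\eps|z|^2$. The term $\be_2$ is needed only in Part II. Both $\eps$ and $\delta$ are always small.

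Write $u=\Re(fa)+\psi$ with $\psi=\pr u\perp\Pi$. The pair $(f,\psi)$ is defined up to sign, and the projection $\pr$ kills $a$ and $\bar a$. Put
\[
\G=\G(u,v),\qquad\mathcal Rf=z\partial_zf-\lambda f,\qquad \N=|\dbar f|+|\partial_yf|+|\mathcal Rf|+\G .
\]
Where $\G\le|z|^\lambda/10$ we say that the sheets are \emph{matched}, and we set $F=f-z^\lambda$. The Dirac equation reads
\begin{equation}\label{L}
\begin{gathered}
L(f,\psi)=-\lambda^{-1}\Re(\partial_zf\,\be),\\
L(f,\psi):=\Re\big(\dbar f\,d\bar z\cdot a+\partial_\alpha f\,dy^\alpha\cdot a-\lambda^{-1}\mathcal Rf\,\D a\big)+\D\psi .
\end{gathered}
\end{equation}
Let $\gamma^\alpha(y)$ be Clifford multiplication by the part of $dy^\alpha$ tangent to $P$ at $(0,y)$. Put $\D_P=\gamma^\alpha\partial_\alpha$ and $d_Pf\cdot a=\partial_\alpha f\,\gamma^\alpha a(0,y)$.

\subsection{Energy estimates}

\begin{lemma}
Off $Z_u$ we have
\begin{align}
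|\D_0Tf|&\lesssim|\nabla\psi|+\eps\N+\delta|\nabla f|,\label{i1}\\
|d_Pf\cdot a|&\lesssim|\D a||\mathcal Rf|+|\nabla\psi|+|\psi|+(|z|+\delta)\N+\delta|\nabla f|,\label{i2}\\
|\partial_i(g^{ij}\partial_j\psi)|&\lesssim\eps(|\nabla\psi|+\N)+\delta|\nabla f| .\label{i3}
\end{align}
\end{lemma}
\begin{proof}
Since $\min_\pm|\partial_zf\mp\lambda z^{\lambda-1}|\lesssim\N/|z|$, the right side of the first line of \eqref{L} is $O(\delta|\nabla f|+\eps|z|\N)$. This gives \eqref{i1}.

At $(0,y)$ we have $dz\cdot a=O(\delta)$. So, up to constant factors and an error $O(\delta)$, $(z,a)$ are cylindrical data for the metric at that point. Freeze the coefficients of $L$ there and use \eqref{orth}. This gives \eqref{i2}.

As $\D^2$ has scalar symbol, $\pr\D^2(fa)=B^i\partial_if+B^0f$ with $B^i,B^0=O(\eps)$. Taking $f=z^\lambda$ gives
\[
\lambda B^z+zB^0=c_1+c_2,\qquad c_j=(\lambda-1)z^{-1}\pr(dz\cdot\be_j)+\pr\D\be_j .
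\]
Here $c_2=O(\eps|z|)$ and $\Re(z^{\lambda-1}c_2)=0$. Thus $c_1$ is bounded, so the numerator of its first term vanishes on $P$ and $c_1=O(\delta)$. Now \eqref{i3} follows from $\pr\D^2u=0$ and $\lambda(B^z\partial_zf+B^0f)=(c_1+c_2)\partial_zf-B^0\mathcal Rf$.
\end{proof}

\begin{lemma}\label{cacc}
The following interior estimates hold.
\begin{enumerate}
\item $\|\N\|_{L^2}+\|\nabla\psi\|_{L^2}\le C\delta$.
\item For $t\ge\delta$, $\|\N\|_{L^2(t<|z|<2t)}\le C\big\||\nabla\psi|+\G\big\|_{L^2(t/2<|z|<4t)}+C\delta t^\lambda$.
\item $\|\nabla\psi\|_{L^2(|z|<t)}\le o(1)\delta$, uniformly as $t\to0$. If $m$ is odd and the sheets are matched for $|z|\ge t$, the bound is $Ct^\sigma\delta$ with a fixed $\sigma>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ be a ball whose radius is a small multiple of its distance to $P$. If the mean of $\G^2$ on $2B$ is at most $c|z|^m$, the H\"older estimate matches the sheets, and elliptic estimates apply to $u-v$. Otherwise $\|u\|_{L^2(2B)}\lesssim\|\G\|_{L^2(2B)}$, and we use the Caccioppoli estimate for $u$. In both cases
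\begin{equation}\label{R}
\|\mathcal Rf\|_{L^2(B)}\lesssim\|\G+\delta|z|^\lambda\|_{L^2(2B)} .
\end{equation}

Next write $f=(f_1+if_2)z^\lambda/|z|^\lambda$, so that $|f_2|\lesssim\G$. The difference $|\D_yTf|^2-|\partial_yf|^2$ is a constant linear combination of the components of $d_y(f_2\,d_yf_1)$. The form $f_2\,d_yf_1$ is single-valued. Integrating by parts in $y$ and using \eqref{orth} and \eqref{i1}, we get, for any cutoff $\chi$ and any $A\subset\C$,
\begin{equation}\label{slice}
\int_{z\in A}\chi^2\N^2\lesssim\int_{z\in A}\chi^2\big(|\nabla\psi|^2+|\mathcal Rf|^2+\delta^2|\nabla f|^2\big)+(\chi^2+|\nabla\chi|^2)\G^2 .
\end{equation}
With \eqref{R} this gives (ii). Testing \eqref{i3} with $\chi^2\psi$ gives $\int\chi^2|\nabla\psi|^2\lesssim\delta^2+\eps\int\chi^2\N^2$, and (i) follows.

By (i),
\begin{equation}\label{circ}
\text{the mean of $|\psi|^2$ over $\{|z|=t\}$ is at most }C\delta^2\log(1/t).
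\end{equation}
Test \eqref{i3} with $\chi_1(|z|)^2\chi_2(y)^2\psi$, where $\chi_1$ is supported in $|z|<t'$. Then
\[
\int\chi_1^2\chi_2^2|\nabla\psi|^2\lesssim\int\chi_2^2|\nabla\chi_1|^2|\psi|^2+\sqrt{t'}\,\delta^2 .
\]
Taking $\chi_1$ affine in $\log\log(1/|z|)$ proves the first part of (iii). For odd $m$, the matched field $\psi$ is antiperiodic on circles, so $\psi/|z|$ is controlled there by $\nabla\psi$. Dyadic cutoffs and hole filling give the second part.
\end{proof}

\subsection{Blow-up limits}

\begin{proposition}\label{blow}
Take configurations with $\eps_j,\delta_j\to0$. Along a subsequence, $\be_{1,j}/\delta_j\to\be_\infty$, and $(u_j-v_j)/\delta_j$ converges off $P$ to some $w\in\V(B_{1/2})$ with $\D_0w=-\Re(z^{\lambda-1}\be_\infty)$. Moreover, as measures on $B_{1/2}$,
\[
\delta_j^{-2}\G_j^2\,dX\rightharpoonup|w|^2dX+\Theta(y)\,dy|_P,\qquad\Theta\asymp\sum_b|h_b|^{(m+2)/b}.
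\]
The $h_b$ are harmonic functions with values in Hilbert spaces, and $b$ runs over $\lambda+1$ and the integers in $(\lambda+1,m]$.
\end{proposition}
\begin{proof}
The assertions about $w$ follow from elliptic estimates and Lemma~\ref{cacc}(i). By \eqref{circ}, $\psi_j/\delta_j$ does not concentrate on $P$. By \eqref{i1} and Lemma~\ref{cacc}(iii),
\begin{equation}\label{tang}
\|\D_yTf_j\|_{L^2(|z|<t_j)}=o(\delta_j)\quad\text{whenever }t_j\to0 .
\end{equation}
Put $\rho_j=\delta_j^{1/(\lambda+1)}$.

\textbf{Step 1: the core.} Let $\hat f_j=\rho_j^{-\lambda}f_j(\rho_jz,y)$. Then $\G(\hat f_j,z^\lambda)$ and $\partial_y\hat f_j$ are bounded in $L^2$, while $\dbar\hat f_j$ and $\D_yT\hat f_j$ tend to zero in $L^2_{\rm loc}$. The single-valued function $q_j=\hat f_j^2-z^m$ is therefore bounded in $L^1_{\rm loc}$, as is $\partial_yq_j$. By \eqref{orth}, $\dbar q_j$ and $\D_yTq_j$ tend to zero in $L^1_{\rm loc}$. Comparing $q_j$ with a radial mollification in $z$, we get a strong $L^1_{\rm loc}$ limit $q$. It is entire in $z$ and harmonic in $y$.

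We have $\G(\hat f_j,z^\lambda)^2\asymp\min(|q_j|,|q_j|^2|z|^{-m})$. So this expression is integrable for $q$, which forces $q=\sum_{b>\lambda+1}h_b(y)z^{m-b}$. By weighted homogeneity, its integral over $z\in\C$ is comparable to $\sum|h_b|^{(m+2)/b}$.

\textbf{Step 2: the neck.} It remains to treat $A_j\rho_j<|z|<1/A_j$, where $A_j\to\infty$ slowly. Choose an even function $\Xi\in C_c^\infty(\C)$ with $\Xi(x)=x-1$ near $1$, and put $F_j=|z|^\lambda\,\Xi(f_j/z^\lambda)$. Outside the set $S=\{\G_j>c|z|^\lambda\}$ we have $|F_j|=\G(f_j,z^\lambda)$ and $|\D_yTF_j|=|\D_yTf_j|$.

Rescale a dyadic annulus of the neck in $z$ alone. There the $H^1$-norms of $F_j$ and $\G(f_j,z^\lambda)$ are bounded by the $L^2$-norm of $\N_j$, and $S$ has measure $O(A_j^{-m-2})$. By Sobolev and H\"older, $S$ contributes $o(1)\|\N_j\|$ to their $L^2$-norms and to $\|\D_yTF_j\|_{L^1}$. By Rellich's theorem, for each $\epsilon>0$,
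\[
\operatorname{dist}_{L^2}(F,\ker\D_yT)\le\epsilon\|F\|_{H^1}+C_\epsilon\|\D_yTF\|_{L^1}.
\]
Sum over the annuli and use \eqref{tang}. Thus $F_j/\delta_j$ is within $o(1)$ of a harmonic function of $y$ with values in $L^2(dz)$. The Gram kernels of these functions subconverge to the Gram kernel of a Hilbert-valued harmonic function, which we call $h_{\lambda+1}$.
\end{proof}

Call $p$ \emph{$\eps$-pinched at scale $r$} if $r\le\eps^2$ and $|N_u(p,s)-\lambda|\le\eps$ for all $s\le r/\eps$.

\begin{lemma}\label{iter}
\begin{enumerate}
\item Let $\iota>0$ and $\rho=\delta^{(1-\iota)/(\lambda+1)}$. If $\eps,\delta$ are small in terms of $\iota$, then $\G\le\frac1{10}\max(|z|,\rho)^\lambda$ in $B_{1/2}$.
\item If the origin is $\eps$-pinched at the scale of the configuration, then
\[
s^{-\lambda-n/2}\|\G\|_{L^2(B_s)}\le C\delta s^{-1/4}\qquad(\delta\le s\le1).
\]
\end{enumerate}
\end{lemma}
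\begin{proof}
Let $e(s)=s^{-\lambda-n/2}\|\G\|_{L^2(B_s)}+A\delta$. We claim that for small $\vartheta$ there are $A$ and $\eps'$ such that $\eps,e(s)\le\eps'$ implies
\begin{gather}
e(\vartheta s)\le C\vartheta^{-\lambda-1}e(s),\label{it1}\\
e(\vartheta s)\ge\vartheta^{-1/4}e(s)\ \Longrightarrow\ e(\vartheta^2s)\ge\vartheta^{-1/4}e(\vartheta s),\label{it2}
\end{gather}
with $C$ independent of $\vartheta$. Otherwise blow up with $A\to\infty$, so that $\be_\infty=0$. The bound \eqref{it1} holds in the limit, because $\Theta$ is bounded and $w$ has degrees at least $-\frac12$.

For \eqref{it2}, split off the terms of degree less than $\lambda$ in $w$, and those of degree less than $b$ in each $h_b$. The remaining terms contribute at most $C$ to the normalised limit excess at every radius. Under the hypothesis of \eqref{it2} the low terms therefore dominate at radius $\vartheta$. From radius $\vartheta$ to $\vartheta^2$ their contribution grows by at least $c\vartheta^{-1/2}$. This proves the claim.

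Iterating \eqref{it1} at each centre on $P$ gives $e(s)\le\eps'$ for $s\ge\rho$. The H\"older estimate then gives (i).

In (ii), suppose that the hypothesis of \eqref{it2} occurs at some $s=\vartheta^i$ before $e$ exceeds $\eps'$. It persists until we reach $s$ with $e(s)\le\eps'$ and $e(\vartheta s)-e(s)\ge\eps'/2$. For small $\eps$ this is impossible, since $u$ and $v$ are both almost homogeneous of degree $\lambda$ at scale $s$. Hence $e(\vartheta^{i+1})\le\vartheta^{-1/4}e(\vartheta^i)$ throughout.
\end{proof}

\section{Excess decay and regularity}\label{s4}

\subsection{Decay of arbitrary order}

\begin{proposition}\label{decay}
Fix an integer $N\ge1$ and $\beta\in(0,1)$. For every small $\tau$ there are $l\in\mathbb N$ and $\eps,C>0$ with the following property, where $\vartheta=\tau^l$. Let $K\ni p$ consist of points that are $\eps$-pinched at scale $r$, and suppose that
\begin{equation}\label{thick}
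K\cap B_{\vartheta r}(p)\text{ cannot be covered by $\tau^{1-d-\beta}$ balls of radius }\tau\vartheta r .
\end{equation}
Let $\bv$ be a polynomial model at $p$ of degree at most $N+1$ which is $\eps$-close to cylindrical data at scale $r$. Suppose that $\delta:=\E(\bv,r)+r^{N+1}\le\eps$. Then there is a polynomial model $\bv'$ at $p$ of degree at most $N+1$, within $C\delta$ of $\bv$ at scale $r$, such that
\[
\E(\bv',\vartheta r)+(\vartheta r)^{N+1}\le\vartheta^N\delta .
\]
\end{proposition}
\begin{proof}
Take counterexamples with $\eps_j\to0$, straighten $\zeta_j$, and apply Proposition~\ref{blow}. Constants in the limit will not depend on $l$.

In normal coordinates, $\be_j$ is a polynomial of bounded degree up to $O(r_j^{N+2})$. Hence $\be_j/\delta_j$ converges smoothly to a polynomial $\be_\infty$. Since $a\wedge(d\zeta\cdot\be)$ is divisible by $\zeta$, Lemma~\ref{alg}(i) applies to $\be_\infty$. After subtracting from $w$ a tangent field with $\dot\be=-\be_\infty$ and $\dot\zeta(0)=0$, we have $\D_0w=0$.

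Let $(z_j,y_j)\in K_j$ converge to $(0,y')$. Apply Lemma~\ref{iter}(ii) at these points to the shifted models $v_j'$ given by $(\zeta_j-z_j,a_j)$. At a fixed radius $s$, the normalised distance between $v_j$ and $v_j'$ is at least $c|z_j|/s$. Therefore
\[
c|z_j|/s\le C(\delta_j+|z_j|)s^{-1/4}+C_s\delta_j ,
\]
and a small fixed $s$ gives $|z_j|\le C\delta_j$. By \eqref{pert}, changing the model by $O(\delta_j)$ does not change $\Theta$. In the limit, Lemma~\ref{iter}(ii) thus gives $h_b(y')=0$ for all $b$. It also shows that the expansion of $w$ at $(0,y')$ has no term of degree below $\lambda$ other than one of the form $T(\xi z^{\lambda-1})$. Hence all defects vanish at $y'$. At the origin $\xi=0$.

Let $N'=2N+m+6$. The zero set of a nonzero polynomial of degree at most $N'$ in the unit ball of $\R^d$ is covered by $C_{N'}\tau^{1-d}$ balls of radius $\tau/4$. For small $\tau$, compactness and \eqref{thick} give
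\[
\sup_{B_\vartheta\cap P}|Q|\le C_\tau\sup_{K_\infty}|Q|
\]
for all such polynomials $Q$, where $K_\infty$ is the limit of $K_j\cap B_\vartheta$. Apply this to the Taylor polynomials of the $h_b$ and of the defects. They are all $O(\vartheta^{N'+1})$ on $B_\vartheta\cap P$.

By Lemma~\ref{alg}(ii), the terms of $w$ of degree at most $\lambda+N$ form a tangent field with $\dot\be=0$ and $\dot\zeta(0)=0$, up to an error $O(\vartheta^{N+1})$ at scale $\vartheta$. Add the two tangent fields, truncate at degree $\lambda+N$, and let $\bv_j'=\bv_j+\delta_j(\dot\zeta,\dot a)$. Then $\limsup\E(\bv_j',\vartheta r_j)/\delta_j\le C\vartheta^{N+1}$. This is a contradiction for large $l$.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}
By stratification it suffices to consider points of a fixed frequency $\lambda\in\frac12\mathbb Z$. Fix a large $N$ and put $\beta=N^{-1/2}$. These points form a countable union of sets $K$, each pinched as finely as we wish at a common scale. Call $i$ \emph{good} for $p\in K$ if \eqref{thick} holds with $r=\tau^i$.

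Fix a pattern of good and bad indices below $I$, and cover the points with that pattern inductively. A ball of radius $\tau^{i+l}$ centred at such a point needs $C\tau^{-n}$ balls of the next radius if $i$ is good, and $C\tau^{1-d-\beta}$ if it is bad. There are $2^I$ patterns; take $\tau^{-\beta}\ge2C$. It follows that the points with at most $\beta I$ good indices below $I$, for infinitely many $I$, form a set $S_N$ of dimension at most $d-1+(n+2)\beta$.

Let $p\in K\setminus S_N$. There are arbitrarily large $i_0$ such that every interval $[i_0,I)$ contains at least $\beta(I-i_0)/2$ good indices. In particular $i_0$ is good. A cone is invariant along the span of its centres of homogeneity. So by \eqref{thick} and compactness, a multiple of $u$ is as close as we wish to cylindrical data at scale $\tau^{i_0}$.

Start there. At a good index, use Proposition~\ref{decay} to advance by $l$. At a bad index, keep the model and advance by one, losing at most $\tau^{-\lambda-n/2}$. Every good index lies in one of the long steps. So at each index $I$ that we reach, $\delta$ has been multiplied by at most $\tau^{N_1(I-i_0)}$, where $N_1=N\beta/2-\lambda-n/2$. The changes of model are summable, so the process continues, and the coefficients of relative degree less than $N_1$ converge. This gives a polynomial model with
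\begin{equation}\label{exp}
\E(\bv_p,r)\le Cr^{N_1-1}.
\end{equation}
Since $N_1\to\infty$, every point outside $\liminf S_N$ is flat. That set has dimension at most $d-1$.

Finally, fix $k$ and take $N_1\gg k$. Split the flat points into countably many sets on which \eqref{exp} holds with uniform constants, uniformly nondegenerate models and nearly parallel tangent planes. If two points of one set are at distance $r$, their models are close in $L^2$ at scale $r$. The graphs $\{\zeta_p=0\}$ and $\{\zeta_{p'}=0\}$ then differ there by $O(r^{k+1})$. Whitney's extension theorem gives a $C^k$ graph which contains the set and is tangent to $\{\zeta_p=0\}$ at each $p$. \qed

\subsection{Proof of Theorem~\ref{B}}
\textbf{Step 1: the frequency.} Points with frequency in $\frac12+\mathbb Z$ are dense in $\mathcal B_u$. Indeed, every ball about a branch point contains a loop with nontrivial monodromy. By Theorem~\ref{C}, a generic translate of a spanning disc meets $Z_u$ only at flat points $p$, and transversally to $\{\zeta_p=0\}$. These intersections are isolated, hence finite in number. The monodromy around each is $(-1)^{2N_u(p)}$, so one of them is a branch point with frequency in $\frac12+\mathbb Z$.

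Continuity at $p_0$ now gives $\lambda=N_u(p_0)\in\frac12+\mathbb Z$. Density and upper semicontinuity give $N_u\ge\lambda$ on $\mathcal B_u$ nearby. So branch points near $p_0$ are pinched as finely as we wish.

\textbf{Step 2: smoothness.} A blow-up along branch points $p_j\to p_0$ and radii $r_j\to0$ is a cone of degree $\lambda$. Its branch points are limits of branch points, so they lie in its subspace of translation invariance. If that subspace had codimension at least three, the cone would be single-valued, and hence a polynomial. This is impossible as $\lambda\notin\mathbb Z$. So the cone is cylindrical, and each point of its axis is a limit of branch points.

Consequently all large indices are good for all nearby $p\in\mathcal B_u$, and \eqref{exp} holds uniformly. Thus $N_u=\lambda$ on $\mathcal B_u$ near $p_0$, and $\mathcal B_u$ lies in a $C^k$ graph $z=g(y)$. It fills the graph by monodromy. The argument applies at every nearby branch point and for every $k$, so $g$ is smooth. Elliptic estimates for $u-v_p$, at the scale of the distance to the graph, also show that $\rho^{-\lambda}u(g(y)+\rho e^{i\theta},y)$ is smooth up to $\rho=0$.

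\textbf{Step 3: analyticity.} We use a partial Legendre transform, as in \cite{KNS,Kru,LPZ}, and Kato's localised translations, as in \cite{Kat,LPZ}. After rescaling, $\xi=(T^*u)^{1/\lambda}$ and $y$ are coordinates, smooth in polar form. In them
\[
z=\varphi(\xi,y),\qquad u=T\xi^\lambda+V(\xi,y),\qquad V\perp\Pi .
\]
For $U=(\varphi,V)$ put $\mathsf dU=(\nabla\varphi,|\xi|^{1-\lambda}\nabla V)$.

For a function $G$ on the double cover of $\{\xi\neq0\}$, let $G_{t,y}$ be the restriction of $G((0,y)+t\,\cdot)$ to $\{1<|\xi|<4,\ |y'|<1\}$. Define
\[
[G]=\sup\frac{\|G_{t,y}-G_{t',y'}\|_{C^{1/2}}}{(t+t'+|y-y'|)^{1/2}},\qquad\|G\|=[G]+\sup\|G_{t,y}\|_{C^{1/2}} .
\]
This is a Banach algebra norm, equivalent to $[G]$ for functions supported in $B_1$. Let $\mathcal X$ be the completion, in the norm $\|\mathsf dZ\|$, of the fields $Z=(\dot\varphi,\dot V)$ supported in $B_1$ with the same polar smoothness as $U$. We claim that
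\begin{equation}\label{sch}
[\mathsf dZ]\le C\big[|\xi|^{1-\lambda}\D_0w\big],\qquad w=\dot V-\lambda T(\xi^{\lambda-1}\dot\varphi).
\end{equation}

We argue by scaling \cite{Sim2}. Suppose that the left side equals $1$ and the right side tends to $0$. Translate and rescale so that a nearly extremal pair has $y=0$ and $t+t'+|y'|=1$. Subtract the leading homogeneous part of $Z$ at the origin, and the constant $\dot\varphi(0)$; this changes neither seminorm. A limit then satisfies $\D_0w=0$ and $w\in\V_{\rm loc}$, with
\[
\|w\|_{L^2(B_r)}\le Cr^{n/2+\lambda+1/2}\quad\text{for all }r>0 .
\]
By Lemma~\ref{lin}(ii), $w=0$. Schauder estimates give convergence in $C^{1,1/2}$ off the axis. In the extremal pair, a radius smaller than a fixed $s$ can be replaced by $s$ at a cost $(2s)^{1/2}$. This contradicts extremality and proves \eqref{sch}.

Now let $U_t(\xi,y)=U(\xi,y+\chi t)$, where $\chi$ is a cutoff in $B_1$ and $t\in\R^d$. Pull back the Dirac equation and multiply it by $|\xi|^{1-\lambda}$. It becomes $\mathcal F(t,U_t-U)=0$, where $\mathcal F$ is an analytic map from a neighbourhood of $0$ in $\R^d\times\mathcal X$ to the above algebra. The derivative $\partial_Z\mathcal F$ is close to the operator in \eqref{sch}, so it is bounded below.

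By Step 2, $t\mapsto U_t-U$ is smooth in $\mathcal X$. Its Taylor coefficients at each small $t$ therefore obey the majorant recursion of the analytic implicit function theorem, which uses only this lower bound. So the map is analytic. Evaluating at $\xi=0$ shows that $g$ is analytic. \qed

\part{Unique continuation from flat points}

From now on the ambient data are real-analytic.

\section{Linear estimates}\label{s5}

The \emph{Lie ball} $\B_r\subset\C^n$ is the convex hull of $\{e^{i\theta}X:X\in B_r\}$. We use three classical facts.
\begin{enumerate}[label=(L\arabic*)]
\item A homogeneous polynomial has the same supremum on $\B_r$ as on $B_r$ \cite{Hua}.
\item By Markov's inequality, a polynomial $A$ of degree $k\ge1$ satisfies $\sup_{B_1}|A|\le Ck^C\||z|^bA\|_{L^2(B_1)}$ for fixed $b\ge-\frac12$.
\item (Two constants theorem) For each $\iota>0$ there is $c>0$ with the following property. If a Banach-valued holomorphic function is bounded by $1$ on the unit disc and by $\delta$ on $[c,\frac12]$, then it is bounded by $\delta^{1-\iota}$ on $|t|\le c$.
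\end{enumerate}

\subsection{Homogeneous expansions with almost no loss of radius}

\begin{lemma}\label{cont}
There is $c>0$ such that the following holds for $0<\eta\le1$. Let $w\in\V(B_1)$ satisfy
\[
\mathscr B_0(w,\phi)=\int\big(B\,\nabla^Gw+\Re(z^{\lambda-1}S)\big)\cdot\nabla^G\phi
\]
for all compactly supported $\phi\in\V$. Suppose that $B,S$ are holomorphic on $\B_1$ and $|B|\le c\eta$. Then $w=\sum w_k$ in $B_{e^{-3\eta}}$, where $w_k$ is homogeneous of degree $\lambda+k\ge-n$, $k\in\mathbb Z$, and
\[
\|w_k\|_{L^2(B_1)}\le C\eta^{-C}e^{2\eta k}\big(\|w\|_{L^2(B_1)}+\sup|S|\big).
\]
The same holds for the product of $w$ with a bounded holomorphic matrix.
\end{lemma}
\begin{proof}
\textbf{Step 1: complex scaling.} Multiply $w$ by a cutoff equal to one on $B_{e^{-\eta}}$. By Lemma~\ref{lin}(i), this adds a source of norm $C\eta^{-C}(\|w\|_{L^2}+\sup|S|)$, supported outside that ball. Put $x=\log|X|$ and $\hat w=|X|^{d/2}w$. The description of $\mathscr B_0$ by Dirichlet integrals gives
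\[
\mathscr B_0(w,w)=\int\big(|\partial_x\hat w|^2+Q(\hat w)\big)dx
\]
for a nonnegative form $Q$ on the sphere. On each sphere, $|X|^{n/2}\nabla^Gw$ is controlled by $\partial_x\hat w$, $Q(\hat w)^{1/2}$ and $\hat w$.

Let $\chi$ equal $1$ for $x\le-2\eta$, equal $0$ for $x\ge-\eta$, and be affine between. For $\varsigma\in(-1,0)$ put $\hat w^\varsigma(x)=\hat w(x+\varsigma\chi(x))$. It solves a problem with principal form
\[
\int\big(b^{-1}|\partial_x\hat w|^2+b\,Q(\hat w)\big)dx,\qquad b=1+\varsigma\chi' .
\]
All data extend holomorphically to $-1<\Re\varsigma<0$, $|\operatorname{Im}\varsigma|<4$. There $\Re b\ge1$ and $|b|\le C/\eta$. On complexified fields, the real part of the form therefore dominates
\[
\mathcal Q=\int\big(|b|^{-2}|\partial_x\hat w|^2+Q(\hat w)\big)dx .
\]
Since $\hat w(0)=0$, we have $|\hat w(x)|^2\le C\mathcal Q/\eta$ for $x\ge-2\eta$. The term involving $B$ is thus bounded by $Cc\,\mathcal Q$. For small $c$, Lax--Milgram and a Neumann series extend $w^\varsigma$ holomorphically, with the bound $C\eta^{-C}(\|w\|_{L^2}+\sup|S|)$.

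On $B'=B_{e^{-2\eta}}$ this continues the function $\varsigma\mapsto e^{-\lambda\varsigma}w(e^\varsigma\cdot)$. If it is $2\pi i$-periodic, its Laurent coefficients in $e^\varsigma$ are the required $w_k$.

\textbf{Step 2: periodicity.} Let $\mathscr P$ be spanned by the monomials $z^a\bar z^by^\gamma$ and their conjugates. Here $b\in\mathbb Z_{\ge0}$, with $a\in\frac12+\mathbb Z$ for odd $m$ and $a\in\mathbb Z_{\ge0}$ for even $m$. This class is stable under differentiation and under multiplication by polynomials. It contains the homogeneous solutions of Lemma~\ref{lin}(ii).

For $S'\in\mathscr P\cap L^2_{\rm loc}$, the equation $\mathscr B_0(w,\phi)=\int S'\cdot\nabla^G\phi$ has a solution in $\mathscr P$. To see this, invert $\partial_z\dbar$ on monomials, inductively in the degree in $y$. This solves the equation off $P$ by a field in $H^1_{\rm loc}$. For the singular mode a polynomial Neumann error remains. We remove it with $T(z^{-1/2}p)$, where $p$ is a harmonic polynomial odd in $|z|$; this field lies in $\mathscr P$.

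We now show by induction that each term of the Neumann series is periodic on $B'$, with Laurent coefficients in $\mathscr P$. Its source has this property. Each of its components in an eigenbasis of $Q$ solves an equation
\[
-\hat w''+\mu^2\hat w=\sum_kc_ke^{(\lambda+d/2+k)x},\qquad \mu\in\lambda+d/2+\mathbb Z .
\]
Solvability in $\mathscr P$ means that the resonant coefficients vanish. So the finite-energy solution contains no terms $xe^{\mu x}$ and has the required periodicity. Its Laurent coefficients differ from the particular solutions by homogeneous solutions, so they lie in $\mathscr P$.
\end{proof}

\subsection{Two estimates on the axis}
Here $y$ are normal coordinates for the induced metric on $P$. The geometry is assumed $\eps$-close to Euclidean, together with sufficiently many derivatives.

\begin{lemma}\label{carl}
Let $\phi=-\tau\log|y|+\tau_1|y|^\beta$, where $0<\beta\le1$ and $\beta^2\tau_1\ge C\eps(1+|\tau|+\tau_1)$. For $W$ compactly supported in $0<|y|<1$,
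\[
\beta^2\tau_1\int|y|^\beta e^{2\phi}|W|^2\frac{dy}{|y|^d}\le C\int e^{2\phi}|y|^2|\D_PW|^2\frac{dy}{|y|^d}.
\]
\end{lemma}
\begin{proof}
Put $x=\log|y|$. Up to a unitary factor and a zeroth-order term $O(\eps|y|)$, we have $|y|\D_P=\partial_x+A(x)$. Here $A$ is symmetric and elliptic, and $\|A'V\|\lesssim\eps|y|(\|AV\|+\|V\|)$. For $V=e^\phi W$,
\[
\int\|(\partial_x+A-\phi')V\|^2=\int\|V'\|^2+\|(A-\phi')V\|^2+\langle(\phi''-A')V,V\rangle .
\]
The errors are absorbed by the second term and by $\phi''=\beta^2\tau_1|y|^\beta$.
\end{proof}

Let $\Gamma$ be the squared ambient distance, continued holomorphically. Let $B_j$ denote a holomorphic amplitude on $P\times P$, bounded with its derivatives, which vanishes to order $j$ on the diagonal.

\begin{lemma}\label{ker}
Let $0<\varpi\le1$ and $\eps\le c\varpi^2$. Let $\varsigma=-\gamma+i\theta$, with $|\theta|\le\pi$ and $\varpi r\theta^2<\gamma\le1$. Evaluate kernels at $(re^\varsigma\omega,r\omega')$, for $\omega,\omega'\in S^{d-1}$. Then $|\Gamma|\ge cr^2\gamma^2$, and as operators on $L^2(S^{d-1})$,
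\[
\|B_0\Gamma^{-d/2}\|\le\frac{Cr^{-d}}{|\sinh\varsigma|},\qquad\|B_3\Gamma^{-d/2-1}\|\le\frac{Cr^{1-d}}{|\sinh\varsigma|}\Big(1+\frac{|\varsigma|^3}{\gamma|\sinh\varsigma|}\Big).
\]
\end{lemma}
\begin{proof}
In the Euclidean case $\Gamma=2r^2e^\varsigma\Gamma_0$, where $\Gamma_0=\cosh\varsigma-\omega\cdot\omega'$. The Poisson kernel
\[
(1-t^2)(1-2t\,\omega\cdot\omega'+t^2)^{-d/2}
\]
acts on spherical harmonics of degree $k$ by a fixed multiple of $t^k$. So $\Gamma_0^{-d/2}$ has norm at most $C/|\sinh\varsigma|$. The distance from $\cosh\varsigma$ to $[-1,1]$ is comparable to $D=\gamma|\sinh\varsigma|$. By Cauchy's estimate, $\Gamma_0^{-d/2-j}$ has norm at most $C^{j+1}D^{-j}/|\sinh\varsigma|$.

Multiplying a kernel by a smooth function costs at most a fixed $C^k$-norm of that function, as one sees from Fourier series. By the binomial series, the bounds therefore survive any perturbation of $\Gamma_0$ whose $C^k$-norm is at most $cD$.

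If $|\varsigma|\ge c$, then $\gamma\gtrsim\varpi r$. As $\Gamma$ has no cubic Taylor terms, the perturbation is $O(\eps r^2)$, which is small compared with $\gamma^2\le D$.

Suppose that $|\varsigma|\le c$. Where $|\omega-\omega'|\ge C|\varsigma|$ we have $|\Gamma|\asymp r^2|\omega-\omega'|^2$, and Schur's test suffices. Localise the remaining part to boundedly overlapping caps of radius $C|\varsigma|$. On the cap centred at $\omega_0$, freeze the induced metric $g$ at $r\omega_0$. By Gauss's lemma, $g^{1/2}$ fixes $\omega_0$ and preserves $\omega_0^\perp$. In the variable $g^{1/2}\omega/|g^{1/2}\omega|$, the perturbation is then $O(\eps r|\varsigma|^3)\ll D$, with derivatives measured at the scale of the cap. Finally, $B_3=O(r^3|\varsigma|^3)$ there.
\end{proof}

\section{Improving the order of approximation}\label{s6}

Fix a flat point $p_0$, and normalise its tangent spinor to be $v_0$. Choose a linear functional $\ell$ with $\ell(a_0)=1$ and $\ell(\bar a_0)=0$. At points $p$ near $p_0$ we use normal coordinates obtained by parallel transport. An \emph{analytic model of radius $R$} at $p$ is:
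\begin{itemize}
\item for odd $m$, a model $(\zeta,a)$ holomorphic on $\B_R$, with $\ell(a)=1$;
\item for even $m$, a real spinor $v$ holomorphic on $\B_R$ which vanishes to order $\lambda$ on an analytic submanifold of codimension two through $p$. Its residual is $\D v$.
\end{itemize}
We denote either by $\bv$, and its zero set by $\Sigma$. Its \emph{leading part} is its scale-invariant Taylor term. We always require this to lie within a fixed small distance $c_1$ of that of $v_0$. For even $m$, the set $\Sigma$ is then cut out transversally by $\partial_z^{\lambda-1}\ell(v)=0$.

The \emph{curvature} of $\bv$ is $R$ plus the suprema over $\B_1$, at scale $R$, of the next $k_0$ derivatives. Here $k_0$ is large and fixed. Shrinking the radius by a factor shrinks the curvature by at least that factor. In $\E$ we now measure the residual by its supremum over $\B_1$.

\begin{proposition}\label{step}
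There are $\sigma_*,\eps_0,c_0,C_0>0$ with the following property. Let
\[
\kappa\ge\tfrac12,\quad\eps\le\eps_0,\quad\Delta\ge C_0(\eps+\kappa^{-1/2}),\quad R'=e^{-\Delta}R,\quad0<r_0\le c_0R' .
\]
Let $\bv,\bv'$ be analytic models at $p$, of radii $R,r_0$ and curvatures at most $\eps,\eps_0$. Suppose that
\[
\E(\bv,r)\le(r/R)^\kappa\quad(r_0\le r\le R),\qquad\E(\bv',r_0)\le(r_0/R)^{2\kappa}.
\]
Then there is an analytic model $\bv''$ of radius $R'$, with the leading part of $\bv'$ and curvature at most $e^{-\Delta}\eps+e^{-\Delta\kappa/2}$, such that
\[
\E(\bv'',r)\le(r/R')^{(1+\sigma_*)\kappa}\qquad(r_0\le r\le R').
\]
\end{proposition}

The proof occupies this section. No constant depends on $\kappa$ or $r_0$. The constants $\eps_0,c_0,C_0$ are chosen last.

\subsection{Normalisations}
Take $R=1$. We first compare the two models at scale $r_0$. For $X$ in $\Omega=\{|y|<|z|,\ \frac14<|X|<\frac12\}$, the function $t^{-\lambda}(v'-v)(tX)$ is bounded and holomorphic in $|t|<1$. By (L3), its $L^2(\Omega)$-norm is at most $Cr_0^{(1-\iota_0)\kappa}$ for $|t|\le c$, with $\iota_0$ as small as we wish.

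For odd $m$, replacing $(t,X)$ by $(-t,-X)$ exchanges the real and imaginary parts of $\zeta^\lambda a$, up to sign. So the bound also holds for the differences of $\zeta^\lambda a$, of $\zeta=\ell(\zeta^\lambda a)^{1/\lambda}$, and of $a$. Estimating Taylor coefficients transfers it to a smaller Lie ball.

Decrease $\kappa$ by the proportion $2\iota_0$, which will be much less than the final gain. For small $c_0$ there is then $r_1=cr_0$ such that
\begin{equation}\label{hyp}
\begin{gathered}
\E(\bv,r)\le r^\kappa\quad(r_1\le r\le1),\qquad \E(\bv',100r_1)\le r_1^{2\kappa},\\
\sup_{\B_1}|\bv'-\bv|\le r_1^\kappa\quad\text{at scale }100r_1 .
\end{gathered}
\end{equation}

\textbf{Notation.} Put $\eta=\eps+\kappa^{-1/2}$, $\bar\kappa=\kappa+10$ and $\delta=r^\kappa$. A quantity measured at scale $r$ is $O(\delta^b)$ if it is at most $e^{C\eta\kappa}r^{b\kappa}$ for $r_1\le r\le e^{-C\eta}$. It is \emph{negligible} if it is $O(\delta^{1+\sigma})$ for some fixed $\sigma>0$.

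This notation absorbs powers of $\bar\kappa$ and changes of radius by $e^{C\eta}$. We may therefore use Cauchy estimates, and the interior estimates of Section~\ref{s3} on balls of relative size $1/\bar\kappa$. At scale $r_1$, a factor $C^\kappa$ is absorbed by an arbitrarily small power of $\delta$. A \emph{shell} is a region of relative width $1/\bar\kappa$ about $|X|=r$; on it $\delta$ varies by a bounded factor.

It suffices to find $\bv''$, with the leading part of $\bv'$, such that $\bv''-\bv=O(\delta)$ on Lie balls and $\E(\bv'',r)$ is negligible.

\textbf{Even models.} For even $m$ we need a pair $(\zeta,a)$. Let $\mathfrak I$ be the ideal of $\Sigma$. We construct analytic pairs with
\[
\be\in\mathfrak I^l,\qquad v-\Re(\zeta^\lambda a)\in\mathfrak I^{\lambda+l}+O(\delta),\qquad l=1,\dots,\lambda+5 .
\]
Start with a defining function $\zeta$ that is conformal on the normal planes. On leading coefficients along $\Sigma$, the operator $\D$ acts as the Dirac operator of the normal plane. Its homogeneous solutions are $\Re(\zeta^jb)$ with $d\zeta\cdot b=0$. As $\D v=O(\delta)$, this gives the case $l=1$.

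Given the case $l$, apply Lemma~\ref{alg}(i) on each normal plane. It removes the leading part of $\be$ by corrections $\dot\zeta\in\mathfrak I^{l+1}$ and $\dot a\in\mathfrak I^l$. The leading part of $v-\Re(\zeta^\lambda a)$ is then $\Re(\zeta^{\lambda+l}b)+O(\delta)$ with $d\zeta\cdot b=0$ on $\Sigma$. Adding $\zeta^lb$ to $a$ gives the case $l+1$.

The last remainder lies in $\mathfrak I^{2\lambda+5}\subset(\zeta^\lambda,\bar\zeta^\lambda)$, and we absorb it into $a$. Now replace $v$ by $\Re(\zeta^\lambda a)$, a change of size $O(\delta)$. The splitting $\be_1=\zeta^{1-\lambda}\D v$, $\be_2=\be-\be_1$ has the properties required in Section~\ref{s3}.

\textbf{Coordinates.} For either parity, take $z=\zeta$, and let $y$ restrict to normal coordinates on $\Sigma$. The residual at $p$ is at most $c_0^\kappa$. So after a rotation and constant normalisations, this change of coordinates is close to the identity, with error at most $C\eta$ on the Lie ball. At each scale we have a configuration of excess $O(\delta)$, with $|\D a|\le C\eps r$.

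\subsection{The neck}
For a small $\iota>0$, define the relative radii
\[
\rho=\delta^{\frac{1-\iota}{\lambda+1}},\qquad\varrho=\delta^{\frac{1-2\iota}{\lambda+1}},\qquad s=\delta^{\sigma_0},\quad\sigma_0=\frac1{12(\lambda+1)} .
\]
By Lemma~\ref{iter}(i), the sheets are matched for $|z|\ge\rho$, and $|f|\lesssim(|z|+\rho)^\lambda$.

Let $\nu_0=-\frac12$ for odd $m$ and $\nu_0=-1$ for even $m$. Write the mode $\nu_0$ of $F$ as $z^{\nu_0}\mathsf h(|z|,y)$. With $t=|z|$, the modes satisfy
\begin{equation}\label{ode}
(\partial_t-\nu/t)F_\nu=2(\dbar F)_{\nu+1}.
\end{equation}
Integrate inwards from $t\sim1/\bar\kappa$ if $\nu>\nu_0$, and outwards from $t\sim\rho$ if $\nu<\nu_0$. By Lemma~\ref{cacc}(i), in the $L^2$-norm with respect to the angle and $y$,
\begin{equation}\label{neck}
\begin{aligned}
\|(F-z^{\nu_0}\mathsf h)(t)\|&=O(\delta)\big(\log(1/t)+\rho^{1/2}t^{-3/2}\big),\\
\|\mathsf h(t)-\mathsf h(t')\|&=O(\delta)\,t^{-\nu_0}\qquad(2\rho\le t'\le t).
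\end{aligned}
\end{equation}

\subsection{The transverse energy}

\begin{lemma}\label{trans}
On each shell, $\|\nabla\psi\|_{L^2(|z|<s)}$ is negligible, with a gain independent of $\iota$.
\end{lemma}
\begin{proof}
For odd $m$ this is Lemma~\ref{cacc}(iii). Let $m$ be even. We fix $\sigma\ll\sigma_1\ll\sigma_0$ and put
\[
s_1=\delta^{\sigma_1},\qquad \Lambda=\log(1/\delta),\qquad \varpi=\sigma/4 .
\]
All radii now depend on $y$ through $r=\max(|y|,r_1)$. We work where $|y|\le e^{-C_2\eta}$, with $C_2$ large, so that $\Lambda\ge C_2\sqrt\kappa$.

Let $\chi$ be a fixed smooth function of $\log(|z|/r)/\log s$, equal to $0$ for $|z|\le s^2r$ and to $1$ for $|z|\ge sr$. Let $\xi(y)$ cut off between $2r_1$ and $3r_1$, and again near the outer radius. Define
\[
h(y)=\xi(y)\int F\,\dbar\chi\,d^2z .
\]
Apart from the factor $\xi$, this is a weighted average of $\pi\mathsf h$. Define also the scale-invariant quantities
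\begin{gather*}
H=r^{-\lambda-1}|h|,\qquad\mu=r^{-\lambda}|\D_P(ha)|,\\
I^2=r^{-m}\int_{|z|<sr}|\nabla\psi|^2d^2z,\qquad\Psi^2=r^{-m-2}s_1^{-2}\int_{s_1r<|z|<2s_1r}|\psi|^2d^2z .
\end{gather*}
Near the inner radius, \eqref{hyp} gives $v'-v=O(\delta)$ and $\pr v'=O(\delta^2+\delta|z|)$. So $h$ and $\Psi$ are negligible there.

Choose $\kappa'\in[(1+\frac\sigma2)\kappa,(1+\sigma)\kappa]$ at distance at least $c\sigma$ from $\mathbb Z$, and put
\[
\|G\|_*^2=\int r^{-2\kappa'}e^{2\varpi\kappa(r-1)}G^2\,\frac{dy}{r^d},\qquad\mathcal M=\|\mu\|_*+\|(\varpi\kappa r)^{1/2}H\|_* .
\]
Terms of size $O(\delta^{1+\sigma_1/4})$ have norm at most $e^{C\eta\kappa}$. So do all contributions from $r\ge e^{-C\eta}$. We omit such terms from \eqref{e1}--\eqref{e3}.

\textbf{Step 1: from $I$ to $\mathcal M$.} Multiply \eqref{i2} by $|\dbar\chi|$ and integrate in $z$, noting that $\|\dbar\chi\|_{L^2(d^2z)}\le C\Lambda^{-1/2}$. By \eqref{neck}, $zF$ is independent of $z$ on the support of $d\chi$, up to a negligible error. Hence differentiating the weight of the average costs a negligible term. For the same reason, and by interior estimates for $\dbar$, the term $\mathcal Rf$ contributes $C\eps rH$. So $\|\mu\|_*\le C\eps\|rH\|_*+C\|\Lambda^{-1/2}I\|_*$. Lemma~\ref{carl} with $\beta=1$ now gives
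\begin{equation}\label{e1}
\mathcal M\le C\|\Lambda^{-1/2}I\|_* .
\end{equation}

\textbf{Step 2: from $\Psi$ to $I$.} Work at scale $r$. Let $l(z)$ be $\log\big(4s_1/\sqrt{|z|^2+s^2}\big)$, cut off between $s_1$ and $2s_1$. Then $l\ge c\Lambda$ for $|z|\le s$, and $\Delta_zl\le Cs_1^{-2}\mathbf 1_{\{s_1<|z|<2s_1\}}$. Test \eqref{i3} with $l\psi$ times a partition of unity in $y$ adapted to the shells. Since $z$ is conformal along $P$, all error terms are $O(s_1^{1/2}\delta^2)$ by \eqref{circ}. Thus
\begin{equation}\label{e2}
\|\Lambda^{-1/2}I\|_*\le C\|\Lambda^{-1}\Psi\|_* .
\end{equation}

We shall prove that
\begin{equation}\label{e3}
\|\Lambda^{-1}\Psi\|_*\le\Big(C\sigma_1+\frac{C_\sigma\log^3\bar\kappa}{C_2\sqrt\kappa}\Big)\mathcal M .
\end{equation}
The constants $C$ in \eqref{e1}--\eqref{e3} do not depend on $\sigma_1$, $\sigma$ or $C_2$. For small $\sigma_1$ and large $C_2$, the three inequalities give $\|\Lambda^{-1/2}I\|_*\le e^{C\eta\kappa}$. Since $r^{-\kappa'}e^{\varpi\kappa(r-1)}\ge\delta^{-1-\sigma/4}$, the lemma follows.

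\textbf{Step 3: a representation formula.} Let $G$ be the Dirichlet Green kernel of $\D^2$ on a small fixed ball about $p_0$. By Hadamard's construction \cite{Had}, near $(p_0,p_0)$ we have
\[
G=U\Gamma^{-d/2}+V\log\Gamma .
\]
Here $U,V$ are analytic, $U$ is scalar on the diagonal, and $V=0$ for odd $d$.

Let $\varphi$ be the single-valued spinor $\tilde u=v+\chi(u-v)$, cut off near the outer radius. It is the potential of $\D\varphi$ for the kernel obtained by applying $\D$ to the second variable of $G$. We have $\D\tilde u=d\chi\cdot(u-v)+(1-\chi)\D v$. Using $\xi$, split $\D\varphi$ into inner, middle and outer parts.

The inner part is $O(s\delta)$ in $L^1$, by \eqref{hyp}. Call its potential $u_{\rm in}$. The potential of the outer part is holomorphic on $\B_{e^{-C\eta}}$ and bounded there by $\bar\kappa^C$, by Lemma~\ref{cont}.

The middle part is $\xi\Re(F\,\dbar\chi\,d\bar z\cdot a)$, up to $O(s^{1/2}\delta)$ in $L^2_yL^1_z$. We replace it by the corresponding density $\Re(h\,d\bar z\cdot a)$ on $P$, which moves each source point by at most $sr$. In every evaluation below, the kernel and its derivatives are bounded by $(\bar\kappa/s_1)^C$. As $\sigma_1\ll\sigma_0$, both errors contribute only omitted terms.

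Integrate the tangential derivatives of $G$ by parts along $P$. After applying $\pr$ at $X=(z,y)$, the middle potential becomes
\begin{equation}\label{pot}
\int_P\Big(K_0\,\D_P(ha)+\big(\eps K_0'+B\,\Gamma^{-d/2-1}\big)h\Big)dy',
\end{equation}
where $K_0,K_0'$ have the same form as $G$, with bounded amplitudes. The last term comes from the normal derivatives of $\Gamma$ at $X'=(0,y')$, which are $O(|z|+|X-X'|^2)$. A conormal at $X'$ maps $\Re(h\,d\bar z\cdot a)$ into the kernel of $\pr$ at $X'$, which gains one more factor. Thus
\[
|B|\le C\eps|X-X'|\big(|z|+|X-X'|^2\big).
\]

Fix $y=r\omega$ and $|z|\sim s_1r$. Let $u_{\rm near}$ be the potential of the middle sources with $|y'|\le re^{2/\bar\kappa}$, and put $u_{\rm far}=\varphi-u_{\rm in}-u_{\rm near}$. Interior estimates give $\nabla(u_{\rm far}-v)=O(\delta)$ near $(0,y)$, and $\pr v=0$. Up to omitted terms, therefore,
\begin{equation}\label{split}
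\psi(z,y)=\pr u_{\rm near}(z,y)+\pr u_{\rm far}(0,y).
\end{equation}
In the first term the kernels are bounded by $C(|y-y'|+s_1r)^{-d}$. The weight in $\|\cdot\|_*$ is decreasing, and $\log(1/s_1)=\sigma_1\Lambda$. Schur's test bounds this term as required in \eqref{e3}.

\textbf{Step 4: the far part.} Let $N=\lceil\lambda+\kappa'\rceil$. For a spinor $\phi$ analytic near $0$, let $\mathcal T\phi$ be $e^{-\varpi\kappa r}$ times the value at $t=r$ of the Taylor polynomial of degree $N-1$ of $e^{\varpi\kappa t}\,\pr\phi(0,t\omega)$.

On $B_{r_1}$, the spinor $\varphi-u_{\rm in}$ differs negligibly from $v'$, and $\pr v'=O(\delta^2)$ on $P$. By (L3), $\mathcal T(\varphi-u_{\rm in})=O(\delta^{1+\sigma_0/8})$. So we may replace the last term of \eqref{split} by
\[
\big(\pr u_{\rm far}(0,y)-\mathcal Tu_{\rm far}\big)-\mathcal Tu_{\rm near}.
\]
By the Schwarz lemma, the outer potential contributes an omitted term.

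Let $\phi$ be the potential of the sources on the sphere $|y'|=r'$. Its contribution is
\[
\frac1{2\pi i}\oint\Big(\frac rt\Big)^Ne^{\varpi\kappa(t-r)}\,\pr\phi(0,t\omega)\,\frac{dt}{t-r},\qquad t=r'e^{-\gamma+i\theta},\quad\gamma=c\varpi r'\theta^2+\frac j{\bar\kappa}.
\]
Here $j=1$ for far sources, so that the contour encloses $r$, and $j=3$ for near sources, so that it does not. By Lemma~\ref{ker}, $\Gamma$ has no zero inside the contour. For small $c$, on the contour we have
\begin{gather*}
|t^{-N}e^{\varpi\kappa t}|\le Cr'^{-N}e^{\varpi\kappa r'},\qquad|t-r|\gtrsim|r-r'|+r'/\bar\kappa,\\
r'+\frac{r'^2|\varsigma|^3}{\gamma|\sinh\varsigma|}\le C_\sigma(\kappa r')^{1/2},\qquad\int_{-\pi}^\pi\frac{d\theta}{|\sinh\varsigma|}\le C\log\bar\kappa ,
\end{gather*}
where $\varsigma=-\gamma+i\theta$. For the third bound, the fraction is at most $C_\sigma r'$ if $|\theta|\le\pi/2$, and at most $Cr'^2/\gamma^2\le C_\sigma\min(1,\bar\kappa r')^2$ otherwise.

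Apply Lemma~\ref{ker} to \eqref{pot}; the logarithmic terms are estimated pointwise. In the weighted variables, the resulting operator on $L^2(dr/r;L^2(S^{d-1}))$ is dominated by the convolution kernel
\[
C_\sigma\log^2\bar\kappa\,\Big(\frac r{r'}\Big)^{N-\lambda-\kappa'}\frac{r'}{|r-r'|+r'/\bar\kappa}.
\]
The exponent lies in $[c\sigma,1-c\sigma]$, so the integral of this kernel is at most $C_\sigma\log^3\bar\kappa$. This proves \eqref{e3}.
\end{proof}

\subsection{The core}

\begin{lemma}\label{core}
For small $\iota$, $\|\G\|_{L^2(|z|<\sqrt s)}$ is negligible on each shell and on $B_{10r_1}$. For even $m$, so is $\mathsf h(t)$ for $\varrho\le t\le\sqrt s$.
\end{lemma}
\begin{proof}
On $B_{10r_1}$ this follows from \eqref{hyp} and \eqref{pert}. On a shell, work at scale $r$. Put $q=f^2-z^m$ and $t=\varrho^{(\lambda+1)/(\lambda+2)}$.

On $|z|<t$, both $q$ and $\dbar q$ are $O(t^\lambda\delta)$ in $L^2$. Write $q$ as the Cauchy transform of $\dbar q$ plus a holomorphic function of $z$. On $|z|<2\varrho$ the first part has norm $O(t^{\lambda+1}\delta)$. The terms of degree greater than $\lambda-1$ in the second have norm $O((\varrho/t)^{\lambda+1/2}t^\lambda\delta)$. The same bounds hold after applying $z\partial_z$. Since $\delta\le\varrho^{\lambda+1}$, we get
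\begin{equation}\label{poly}
\varrho^{-m}q(\varrho z,y)=\sum_{0\le k\le\lambda-1}Q_k(y)z^k+O(\delta^\sigma)\quad\text{in }L^2(|z|<2),
\end{equation}
also after applying $z\partial_z$. Here and below $\sigma$ is independent of $\iota$.

In unscaled variables we may take $Q_k=(r\varrho)^{k-m}q_k$ with $r=|y|$, where $q_k(y)$ is a smooth radial average of $z^{-k}q$ over $r\varrho<|z|<2r\varrho$. Differentiating the radius of this average produces only $\dbar q$. Multiply \eqref{i2} by $2|f|$, note that $2f\mathcal Rf=z\partial_zq-mq$, and use \eqref{poly} and Lemma~\ref{trans}. On each shell,
\[
(r\varrho)^{k-m}\,r|\D_P(q_ka)|\le C\eps r\sum_l|Q_l|+O(\delta^\sigma)\quad\text{in }L^2 .
\]
The $Q_k$ are bounded, and they are $O(\delta^\sigma)$ near the inner radius.

Cut off at both ends and apply Lemma~\ref{carl} to each $q_ka$. Use
\[
e^\phi=(r\varrho)^{k-m}r^{-2\tau_1}e^{\tau_1(r^\beta-1)},\qquad\tau_1=\sigma\kappa/4,\quad\beta=\sigma/16 .
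\]
After summing over $k$, the terms $C\eps r|Q_l|$ are absorbed. Since $e^{r^\beta-1}\ge r$, we obtain $Q_k=O(\delta^{\sigma/8})$ on each shell.

Now $\G^2\lesssim|q|+|\psi|^2$, so $\int_{|z|<2\varrho}\G^2=O(\delta^{2-4\iota+\sigma/8})$. For even $m$ we also get $\mathsf h=O(\delta^{1-2\iota+\sigma/8})$ at radius comparable to $\varrho$. Fix $\iota\ll\sigma$. The remaining assertions follow by integrating \eqref{neck} over $\varrho<t<\sqrt s$, since $\rho/\varrho$ is a positive power of $\delta$.
\end{proof}

\subsection{Linear approximation}

\begin{lemma}\label{appr}
There is a fixed linear equation of the type in Lemma~\ref{cont} with the following property. For $10r_1\le r\le e^{-C\eta}$, it has a solution $w^r$ on $B_r$, of size $O(\delta)$ in $\V$, such that $u-v-w^r$ is negligible in $L^2(|z|>2s)$.
\end{lemma}
\begin{proof}
For even $m$ the equation is $\D^2w=-\D^2v$. By Lemma~\ref{core} and \eqref{neck}, $\D\tilde u$ is negligible in $L^2_yL^1_z$. Subtract from $\tilde u-v$ the potential of its part in $|y|\le re^\eta$. The kernel is $O(|X-X'|^{-d-1})$, so by Young's inequality this potential is negligible in $L^2(|z|>2s)$. Interior estimates give the bound in $\V$.

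For odd $m$ we identify $w$ with its components $(F,\psi)$. The equation is
\[
\int\big\langle Lw+\Re(z^{\lambda-1}\be),\D_0\phi\big\rangle=0 .
\]
By \eqref{L}, $L(u-v)+\Re(z^{\lambda-1}\be)$ is negligible on $|z|>s$. By \eqref{neck} and Lemma~\ref{cacc}(ii),(iii),
\[
\big\|\N+|\nabla\psi|\big\|_{L^2(|z|\sim t)}=O(\delta)\big(t^\sigma+(\rho/t)^{1/2}\big).
\]
Insert this in \eqref{ode}. Let $\bar{\mathsf h}(y)$ be the average of $\mathsf h$ over $s<|z|<2s$. Then $s^{-1}(F-z^{-1/2}\bar{\mathsf h})$ is negligible in $L^2(s<|z|<2s)$, and by antiperiodicity so is $s^{-1}\psi$.

On that annulus, interpolate between $(F,\psi)$ and $(z^{-1/2}\bar{\mathsf h},0)$, and use the latter inside. The resulting field is negligible in $\V(|z|<2s)$, so it solves the equation up to a negligible error. Let $w^r$ be the solution with the same boundary values, which exists by Lemma~\ref{lin}(i).
\end{proof}

\subsection{The new model}
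For even $m$ put $W=v'-v$. For odd $m$ put
\[
W=\Re(z^{\lambda-1}A),\qquad A=\lambda(\zeta'-\zeta)a+z(a'-a).
\]
Let $\kappa'=(1+\sigma')\kappa$, where $\sigma'$ is much smaller than all the preceding gains. Let $W_k$ be the term of degree $\lambda+k$ in $W$, and let $W_\le=\sum_{k\le\kappa'}W_k$.

Take radii in geometric progression with ratio $e^{-1/\bar\kappa}$. By Lemmas~\ref{appr} and~\ref{lin}(i), the difference of two consecutive solutions $w^r$ is negligible. It solves the homogeneous equation, so Lemma~\ref{cont} bounds each of its homogeneous terms. At the innermost radius, $w^r-W$ is negligible by \eqref{hyp} and \eqref{pert}. By (L3), so are its terms with $k\le\kappa'$.

Sum the differences from the inside for $k\le\kappa'$, and from the outside for $k>\kappa'$. Both sums are geometric. On $B_{re^{-C\eta}}$ they give, in $L^2$,
\begin{equation}\label{camp}
W_k=O(\delta)\quad(k\le\kappa'),\qquad w^r-W_\le=O(\delta^{1+\sigma'}).
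\end{equation}

Suppose that $m$ is odd. The values of $W_k$ at $X$ and $-X$ give both the real and the imaginary part of $z^{\lambda-1}A_{k+1}$. By (L1) and (L2), $A_{k+1}=O(\delta)$ on Lie balls for $k\le\kappa'$. Now
\[
\lambda(\zeta'-\zeta)=\ell(A),\qquad z(a'-a)=A-\ell(A)a .
\]
So the Taylor polynomials of $\zeta'-\zeta$ and $a'-a$, of degrees at most $\kappa'+1$ and $\kappa'$, are $O(\delta)$. Add them to $\bv$ to define $\bv''$.

Suppose that $m$ is even. Then $W_\le=O(\delta)$ on Lie balls. For $\tilde v=v+W_\le$, the equation defining $\Sigma$ cuts out a graph $z=g(y)$ with $g=O(\delta)$. Define $v''$ by subtracting from $\tilde v$ its Taylor polynomial of degree $\lambda-1$ in $z-g$ and $\bar z-\bar g$. The subtracted term is $O(\delta)$. It vanishes to order greater than $\lambda+\kappa'$ at $0$, because $\tilde v-v'$ does and the same construction applied to $v'$ subtracts nothing.

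In both cases $\bv''-\bv=O(\delta)$, and $\bv''$ agrees with $\bv'$ at $0$ up to relative degree $\kappa'$. By the Schwarz lemma and \eqref{pert}, $v''-v-W_\le$ is negligible on $|z|>s$. With \eqref{camp} and Lemmas~\ref{core} and~\ref{appr}, this shows that $\G(u,v'')$ is negligible on each shell and on $B_{10r_1}$. It is therefore negligible on each ball.

The residual of $\bv''$ is $O(\delta)$ on Lie balls. Its terms of relative degree at most $\kappa'$ are those of the residual of $\bv'$, which are negligible by \eqref{hyp}. The rest is $O(\delta^{1+\sigma'})$ by the Schwarz lemma. This proves Proposition~\ref{step}. \qed

\section{Propagation and conclusion}\label{s7}

We may assume $\sigma_*\le1$. Put
\[
\kappa_j=\tfrac12(1+\sigma_*)^{j-1},\qquad\eps_j=\frac{\eps_1}j,\qquad R_{j+1}=\frac j{j+1}\,e^{-C_1\kappa_j^{-1/2}}R_j .
\]
Choose $\eps_1$ small and then $C_1$ large. Proposition~\ref{step} then takes the parameters $(\kappa_j,\eps_j,R_j)$ to $(\kappa_{j+1},\eps_{j+1},R_{j+1})$. Since $\sum\kappa_j^{-1/2}<\infty$,
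\begin{equation}\label{harm}
R_j\asymp R_1/j .
\end{equation}

Let $H_j(p,r_0)$ be the statement that some analytic model $\bv_j$ at $p$, of radius $R_j$ and curvature at most $\eps_j$, satisfies
\[
\E(\bv_j,r)\le(r/R_j)^{\kappa_j}\qquad(r_0\le r\le R_j).
\]
Call $p$ a \emph{$k$-point} if there is $r_0\le c_0R_k$ such that:
\begin{enumerate}[label=(\alph*)]
\item $H_1(p,r_0)$ holds;
\item some analytic model at $p$, of radius $r_0$ and curvature at most $\eps_0$, has excess at radius $r_0$ at most $(r_0/R_j)^{2\kappa_j}$ for all $j<k$.
\end{enumerate}
By Proposition~\ref{step}, $H_j(p,r_0)$ then holds for all $j\le k$, and $\bv_2,\dots,\bv_k$ have the same leading part. If $R_1$ is small, the flat point $p_0$ is a $k$-point for every $k$.

\begin{lemma}\label{move}
There are $J,k_1,c_2>0$ such that the following holds for small $R_1$. Let $p\in B_{c_2R_1}(p_0)$ be a $k$-point with $k\ge k_1$. Then every point $p'$ of the zero set of $\bv_k$ within distance $r_0':=c_0R_k$ of $p$ is a $(k-J)$-point.
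\end{lemma}
\begin{proof}
For (b), use $\bv_k$ recentred at $p'$. Its excess at radius $r_0'$ is at most $C(3c_0)^{\kappa_k}\le e^{-\kappa_k}$. For $j\le k-J$ and large $J$,
\[
2\kappa_j\log(R_j/r_0')\le C(k-j)(1+\sigma_*)^{j-k}\kappa_k\le\kappa_k .
\]

For (a), let $\bv$ be the common leading part of $\bv_2$ and $\bv_k$, translated to $p'$. By \eqref{harm}, $p'$ lies within $C(r_0')^2/R_1$ of the axis of that leading part. So $H_2(p,r_0)$ gives
\[
\E(\bv,r)\le C(r/R_1)^{\kappa_2}\qquad(r_0'\le r\le R_2/4).
\]
As $\kappa_2>\frac12$, this is at most $\frac14(r/R_1)^{1/2}$ for $r\le c_3R_1$, where $c_3$ is small and fixed.

If $R_1$, $c_2$ and $1/k_1$ are small enough, then $u$ is as close as we wish to $v_0$ at all scales in $[c_3R_1,R_1]$ about $p'$. Both $v$ and $v_0$ are homogeneous. Hence $\E(\bv,r)\le c_3^{1/2}\le(r/R_1)^{1/2}$ at those scales. For small $c_3$, the same comparison places $\bv$ within $c_1/2$ of the data of $v_0$. So the leading parts used in (a) and (b) remain within $c_1$ of those data.
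\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $p_0$ be a flat point, and fix $y$ with $|y|\le c_2R_1/2$ in the chart at $p_0$. One application of Lemma~\ref{move} can change the $y$-coordinate by any vector of length at most $c_0R_k/2$. It moves the point by at most twice that length. By \eqref{harm}, the series $\sum_iR_{k+iJ}$ diverges. So for each $k\ge k_1$, starting at $p_0$ with a sufficiently large index, we reach a $k$-point with the given coordinate $y$.

Let $k\to\infty$. A limit point $p(y)$ satisfies $H_1(p(y),r_0)$ for every $r_0>0$, with one fixed homogeneous model. Hence $N_u(p(y))=\lambda$. Moreover, in a ball of fixed radius about $p(y)$, the set $Z_u$ lies in a narrow cone about a plane close to $P$. Thus $p(y)$ is the only zero near $p_0$ with coordinate $y$. We conclude that $N_u$ is constant on $Z_u$ near $p_0$.

It follows that $\mathcal J_u$ contains no flat point, so $\dim_{\mathcal H}\mathcal J_u\le n-3$ by Theorem~\ref{C}. By Theorem~\ref{B}, $\mathcal B_u\setminus\mathcal J_u$ is a real-analytic submanifold of codimension two.
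\end{proof}

\begin{thebibliography}{Sim97}
\bibitem[CH26]{CH} J. Chen and S. He, \emph{Examples of $\mathbb Z/2$-harmonic 1-forms}, arXiv:2609.18915.
\bibitem[CN13]{CN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013).
\bibitem[FZ21]{FZ} F. Franceschini and W. Zato\'n, \emph{$C^\infty$ partial regularity of the singular set in the obstacle problem}, arXiv:2102.00923.
\bibitem[Had23]{Had} J. Hadamard, \emph{Lectures on Cauchy's problem in linear partial differential equations}, Yale University Press, 1923.
\bibitem[Hua63]{Hua} L. K. Hua, \emph{Harmonic analysis of functions of several complex variables in the classical domains}, Amer. Math. Soc., 1963.
\bibitem[JK85]{JK} D. Jerison and C. Kenig, \emph{Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. 121 (1985).
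\bibitem[Kat96]{Kat} K. Kato, \emph{New idea for proof of analyticity of solutions to analytic nonlinear elliptic equations}, SUT J. Math. 32 (1996).
\bibitem[KNS78]{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978).
\bibitem[Kru14]{Kru} B. Krummel, \emph{Constant frequency and the higher regularity of branch sets}, arXiv:1410.7339.
\bibitem[KW13]{KW} B. Krummel and N. Wickramasekera, \emph{Fine properties of branch point singularities: two-valued harmonic functions}, arXiv:1311.0923.
\bibitem[LPZ26]{LPZ} Y. Li, D. Parise and Y. Zhang, \emph{On the regularity of branching loci for $\mathbb Z_2$-harmonic spinors}, arXiv:2611.21174.
\bibitem[Saw84]{Saw} E. Sawyer, \emph{Unique continuation for Schr\"odinger operators in dimension three or less}, Ann. Inst. Fourier 34 (1984).
\bibitem[Sim93]{Sim} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).
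\bibitem[Sim97]{Sim2} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem[Tau14]{Tau} C. H. Taubes, \emph{The zero loci of $\mathbb Z/2$ harmonic spinors in dimension 2, 3 and 4}, arXiv:1407.6206.
\bibitem[TW20]{TW} C. H. Taubes and Y. Wu, \emph{Examples of singularity models for $\mathbb Z/2$ harmonic 1-forms and spinors in dimension 3}, arXiv:2001.00227.
\bibitem[Whi97]{Whi} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997).
\bibitem[Zha17]{Zha} B. Zhang, \emph{Rectifiability and Minkowski bounds for the zero loci of $\mathbb Z/2$ harmonic spinors in dimension 4}, arXiv:1712.06254.
\end{thebibliography}
\end{document}
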